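\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref,times,mathptmx,xspace}

\newcommand{\ghd}{\textsc{ghd}\xspace}
\renewcommand{\b}{\{-1,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\RR}{R}
\DeclareMathOperator{\icost}{icost}
\DeclareMathOperator{\qcost}{qcost}
\DeclareMathOperator{\noisyR}{noisyR}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sign}{sign}
\newcommand{\Rdt}{\RR^{\mathrm{dt}}}
\newcommand{\dkl}[2]{\mathrm{D}_{\mathrm{KL}}({#1}\parallel{#2})}

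\title{Information Complexity versus Decision Trees and\\
Applications to Correlated Sources and Gap-Hamming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Lower bounds for Gap-Hamming-Distance (GHD), for estimating a correlation,
  and for finding a correlated pair of coordinates all say that two players
  cannot do much better than to compare raw coordinates of their inputs. Each
  of these bounds has its own proof. Here, we prove a statement of this kind
  about protocols themselves, with no reference to the problem being solved.
  Suppose that the players' $i$th bits have correlation $\rho z_i$, for an
  unknown $z\in\b^n$. If a protocol has $r$ rounds and $\rho\le c/\log(2rn)$,
  then a randomized decision tree reading $z$ can produce its transcript with
  {\em exactly} the right distribution, using $O(\rho(I+1))$ expected queries,
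  where $I$ is the information cost. The factor $\rho$ is optimal.

  As applications, we show that exchanging raw samples is optimal, up to one
  logarithm, for {\em every} inference task about weak correlations, and that
  GHD on polylogarithmically many bits is a lifting gadget for randomized query
  complexity. The proof removes the input coordinates one at a time, and pays
  for each query with the information that disappears along with the
  coordinate. We are not able to handle constant $\rho$.
\end{abstract}

\section{Introduction}

We study two-party protocols in which Alice holds $x\in\b^n$, Bob holds
$y\in\b^n$, and what they wish to learn is a property of the way $x$ and $y$
are correlated. For $\theta\in[-1,1]^n$, put
\[
  \sigma_\theta(x,y) = 4^{-n}\prod_{i=1}^n (1+\theta_i x_i y_i) \, .
\]
Under this distribution each input is uniform on its own, and
$\E[x_iy_i]=\theta_i$. The uniform distribution is $\mu=\sigma_0$. Our goal is
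to understand everything that a cheap protocol can find out about $\theta$.

\subsection{One Intuition and Its Many Proofs}

The best-known problem of this type is Gap-Hamming-Distance:
\[
  \ghd_m(x,y) = \begin{cases}
    -1, & \text{if } \langle x,y\rangle \le -\sqrt m \, ,\\
    1, & \text{if } \langle x,y\rangle \ge \sqrt m \, ,
  \end{cases}
  \qquad x,y\in\b^m \, .
\]
It requires $\Omega(m)$ communication~\cite{CR12}. Chakrabarti, Kondapally and
Wang~\cite{CKW12} pointed out that the reason seems obvious, since a protocol
has to attend to most coordinates and ought to pay for each in information, and
that this reasoning is nevertheless hard to make rigorous. They went through
the corruption bound instead. The two conjectures in their paper have since
been settled: information complexity subsumes smooth corruption~\cite{KLL15},
and $\ghd$ has linear information complexity under $\mu$~\cite{BGPW16}. The
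direct sum question that motivated them has very recently been answered up to a
doubly logarithmic factor, by Gao, Yao and Zhou~\cite{GYZ26}.

The same intuition lies behind a number of other results. Examples are the
bounds of Hadar et al.~\cite{HLPS19} for estimating a correlation, of Dagan and
Shamir~\cite{DS18} for detecting a correlated pair, and of Girish et
al.~\cite{GSTW23} for Fourier growth. Each of these bounds one particular
quantity. We would like to turn the intuition itself into a theorem, which says
{\em which} coordinates a given protocol attends to, and that there are few of
them.

\subsection{First Contribution: Protocols versus Decision Trees}

The natural language for such a theorem is that of decision trees. Here is the
statement that we believe to be true.

\begin{conjecture} \label{conj:main}
  There is a constant $\rho>0$ such that, for every $C$-bit protocol, a
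  randomized decision tree making $O(C)$ expected queries to $z\in\b^n$ can
  sample the transcript under $\sigma_{\rho z}$.
\end{conjecture}

Some noise is necessary, because for $\rho=1$ two bits of communication reveal
the parity of $z$. We do not prove the conjecture. What we prove is the case in
which $\rho$ is inverse-logarithmic, and there we obtain more: communication is
replaced by information, and the number of queries shrinks with $\rho$. A
precise version of the following statement appears as Theorem~\ref{thm:sim}.

\begin{theorem} \label{thm:sim-inf}
  Let $P$ be an $r$-round protocol and let $\rho\le c/\log(2rn)$, for a small
  absolute constant $c$. Then there is a randomized decision tree that, on each
  input $z$, outputs a sample from the exact distribution of the transcript of
  $P$ under $\sigma_{\rho z}$. It makes $O(\rho(I+1))$ expected queries, where
  $I$ is the information cost of $P$ under $\sigma_{\rho z}$.
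\end{theorem}

The messages of $P$ may be arbitrarily long, and a polynomial number of rounds
affects only the constant $c$. The bound $\rho I$ cannot be improved, even for
the protocol that simply exchanges some coordinates.

The proof is self-contained and does not pass through corruption, discrepancy
or Fourier analysis. It does not use concentration of measure or
hypercontractivity either. Its ingredients are the chain rule for mutual
information and basic facts about martingales.

\subsection{Second Contribution: Optimality of Sampling, and Gap-Hamming as a Gadget}

Suppose the players hold $m$ independent samples from $\sigma_\theta$. The naive
way for them to learn about $\theta$ is to pick a coordinate $i$, compare their
$i$th bits in a fresh sample, and repeat adaptively. This costs two bits per
comparison, and amounts to tossing a $\pm1$ coin of mean $\theta_i$. Call such
a procedure a {\em sampling algorithm}.

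\begin{theorem} \label{thm:samp-inf}
  Suppose each $\theta_i$ lies within $c/\log(2rnm)$ of a known number in
  $[-\frac12,\frac12]$. Then every $r$-round protocol with information cost $I$
  is simulated exactly by a sampling algorithm that makes $O((I+1)\log(2rnm))$
  expected tosses.
\end{theorem}

Since the simulation is exact, this covers all estimation and testing problems
at once, with any prior, any loss function and any structural constraint on
$\theta$. In this range of correlations, a lower bound on adaptive sampling is
a lower bound on communication, up to one logarithm.

Our other application concerns the composed problem $f\circ\ghd_m$, in which
the players hold $n$ instances of $\ghd_m$ and must evaluate a partial function
$f$ on the $n$ answers. We write $\Rdt(f)$ for randomized query complexity, and
$\noisyR(f)$ for the noisy query complexity of Ben-David and
Blais~\cite{BB20}.

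\begin{theorem} \label{thm:ghd-inf}
  If $m$ is at least a large constant times $\log^3(2n)$, then every
  non-constant partial function $f$ on $n$ bits satisfies
  \[
    \RR(f\circ\ghd_m) = \Omega\bigg(\sqrt{\frac{m}{\log(2n)}}\;\Rdt(f)
      ~+~ \frac{m\,\noisyR(f)}{\log(2n)\log(2nm)}\bigg) \, .
  \]
\end{theorem}

The same bound holds, up to an additive constant, for the information cost of
protocols with polynomially many rounds. Since
$\RR(f\circ\ghd_m)\le(m+1)\Rdt(f)$, the theorem is tight up to two logarithms
whenever $\noisyR(f)=\Theta(\Rdt(f))$. Both applications are proved in
Section~\ref{sec:apps}. We note that for a single instance of $\ghd$, the
specialized arguments cited above do better by a logarithm.

\subsection{Lifting}

A theorem that turns protocols for $f\circ g$ into decision trees for $f$ is
called a {\em lifting theorem} with gadget $g$. For randomized protocols, the
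first such theorem is due to G\"o\"os, Pitassi and Watson~\cite{GPW17}. It was
extended to gadgets of low discrepancy by Chattopadhyay et al.~\cite{CFK21} and
by Manor and Meir~\cite{MM22}. These theorems need the discrepancy of $g$ to be
{\em polynomially} small in $n$, and they charge for communication. They
proceed through the protocol one message at a time, maintaining a dense
rectangle. Beame and Koroth~\cite{BK23} showed that this invariant breaks down
for very small gadgets.

In Theorem~\ref{thm:sim-inf}, the role of discrepancy is played by $\rho$, which
need only be {\em logarithmically} small. Our simulation proceeds one
coordinate at a time, and rewrites the entire protocol at each step.

\paragraph{Comparison with Composition Theorems.}
A different line of work allows small or arbitrary gadgets, at the price of
lifting a weaker measure of $f$. This includes adversary bounds~\cite{ABK21}
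and total influence~\cite{Saw26}. There are also results for particular outer
functions, such as gap-majority~\cite{SY26}. These results are incomparable
with ours: they are more liberal about the gadget, but they do not produce a
decision tree.

\section{Preliminaries} \label{sec:prelim}

Our protocols use a public coin with countably many outcomes, as well as
private coins. An $r$-round protocol sends at most $r$ messages, each from a
finite set. We regard the public coin as a part of the {\em transcript} $\Pi$,
and the output as a function of $\Pi$. The information cost~\cite{CSWY01} of a
protocol $P$ under an input distribution $\lambda$ is
\[
  \icost^\lambda(P) = \I(XY:\Pi) \, , \qquad (X,Y)\sim\lambda \, .
\]
We measure information in nats. The information cost is at most the
communication cost, and it is a concave function of $\lambda$, because mutual
information is concave in the input distribution of a fixed channel.

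For a partial function $F$, we let $\RR(F)$ be its randomized communication
complexity with worst-case error $1/4$. We let $\IC^{[r]}(F)$ be the infimum of
$\max_\lambda\icost^\lambda(P)$ over the $r$-round protocols $P$ with this
error, where $\lambda$ ranges over all distributions on pairs of inputs, whether
or not they satisfy the promise. Thus $\RR(F)\ge\IC^{[r]}(F)$ whenever
$r\ge\RR(F)$.

A {\em coin of mean $\beta$} is a $\pm1$ random variable with expectation
$\beta$. For a partial function $f$ on $\b^n$, we let $\Rdt(f)$ be its
randomized query complexity with error $1/3$. A noisy query to a bit $w_i$ with
parameter $\eta\in(0,1]$ returns a fresh coin of mean $\eta w_i$, and costs
$\eta^2$. We let $\noisyR(f)$ be the least worst-case expected cost of computing
$f$ with error $1/3$ by such queries.

We shall need two standard tools.

\begin{fact}[Skorokhod embedding; see \cite{MP10}] \label{fact:skor}
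  Let $W$ take finitely many values in $[-1,1]$. Then there is a continuous
  martingale with values in $[-1,1]$, namely a stopped Brownian motion, that
  starts at $\E W$ and whose final value is distributed as $W$. \qed
\end{fact}

\begin{fact}[Huber~\cite{Hub16}] \label{fact:huber}
  Let $L>1$ and $0<\eps<1$. There is a procedure that, given independent bits
  each equal to $1$ with an unknown probability $p\le(1-\eps)/L$, outputs $1$
  with probability exactly $Lp$, and reads at most $9.5L/\eps$ bits in
  expectation. \qed
\end{fact}

\section{Information Complexity versus Decision Trees} \label{sec:sim}

We can now state our main theorem in full. Put
\[
  \Lambda(n,r) = \ln\big(3n(n+r)\big) \, , \qquad
  \rho^*(n,r) = \frac{10^{-5}}{\Lambda(n,r)} \, .
\]

\begin{theorem}[Precise restatement of Theorem~\ref{thm:sim-inf}] \label{thm:sim}
  Let $P$ be an $r$-round protocol on $\b^n\times\b^n$, and let
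  $0<\rho\le\rho^*(n,r)$. Then there is a randomized decision tree such that,
  for every $z\in\b^n$,
  \begin{enumerate}
    \item its output on $z$ has the same distribution as the transcript of $P$
    under $\sigma_{\rho z}$; and
    \item its expected number of queries on $z$ is at most
    $5000\,\rho\,\big(\icost^{\sigma_{\rho z}}(P)+1\big)$.
  \end{enumerate}
\end{theorem}

To prove this, we introduce objects that lie between protocols and decision
trees. Fix $n$, $r$ and $\rho$ as in the theorem, and let $0\le k\le n$. In a
{\em $k$-hybrid}, the players have inputs $x,y\in\b^k$, and they have joint
access to an oracle holding $z_{k+1},\ldots,z_n$. First the public coin is
tossed. Then comes a sequence of {\em turns}. In a turn, one player sends a
message, after which the oracle may be asked for one bit. The answer is appended
to the transcript. The transcript so far determines who speaks, which bit is
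queried (if any), and when to stop. A player may take several turns in a row.

A player is allowed to remember her earlier private coin tosses. However, we can
always replace her strategy by one that draws each message from its conditional
distribution given her input and the transcript so far. This does not change the
distribution of the transcript on any input.

For a $k$-hybrid $H$ and $z\in\b^n$, we run $H$ on
$(X,Y)\sim\sigma_{(\rho z_1,\ldots,\rho z_k)}$, with the oracle holding the
remaining bits of $z$. We denote by $\icost_z(H)$ the mutual information between
$XY$ and the transcript, and by $\qcost_z(H)$ the expected number of queries.
Notice that an $n$-hybrid is a protocol, whereas a $0$-hybrid is a randomized
decision tree. The following lemma takes one step from the former towards the
latter.

\begin{lemma}[Elimination] \label{lem:elim}
  Let $1\le k\le n$, and let $H$ be a $k$-hybrid with at most $T\le n+r$ turns.
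  Then there is a $(k-1)$-hybrid $H'$ with at most $T+1$ turns, and a map from
  transcripts of $H'$ to transcripts of $H$, with the following properties for
  every $z\in\b^n$. The image of the transcript of $H'$ is distributed as the
  transcript of $H$, and there is a number $\cE\ge0$ such that
  \begin{align}
    \qcost_z(H') &\le \qcost_z(H) + 288\,\rho\,\cE \, , ~~\text{and}
      \label{eq:elim-q}\\
    \icost_z(H') &\le \icost_z(H) - \frac{\cE}{16} + \frac{64\rho}{n} \, .
      \label{eq:elim-i}
  \end{align}
\end{lemma}

We stress that $H'$ does not depend on $z$, although $\cE$ does. We prove the
lemma in Section~\ref{sec:elim}.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
  Put $H_n=P$, and obtain $H_{k-1}$ from $H_k$ by Lemma~\ref{lem:elim}. This is
  legitimate, because $H_k$ has at most $r+n-k$ turns. The tree runs $H_0$ and
  applies the $n$ maps given by the lemma to its transcript. Its output then has
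  the required distribution.

  Since $288\cdot16=4608$, inequalities~\eqref{eq:elim-q}
  and~\eqref{eq:elim-i} show that each step increases the quantity
  $\qcost_z+4608\rho\icost_z$ by at most $4608\rho\cdot64\rho/n$. We have
  $\qcost_z(H_n)=0$ and $\icost_z(H_0)=0$. Therefore
  \[
    \qcost_z(H_0) \le 4608\,\rho\,\big(\icost^{\sigma_{\rho z}}(P)+64\rho\big)
    \le 5000\,\rho\,\big(\icost^{\sigma_{\rho z}}(P)+1\big) \, . \qedhere
  \]
\end{proof}

To see that the bound is tight, let the players announce their first $\ell$
coordinates. The information cost is at most $2\ell$. For $i\le\ell$, flipping
$z_i$ moves the transcript by statistical distance $\rho$. An exact simulation
must therefore read $z_i$ with probability at least $\rho$, and so it makes at
least $\rho\ell$ queries in expectation.

The theorem also has a consequence for the rectangular distribution $\mu$. For a
protocol $P$ with output in $\b$, let $h(w)$ be its expected output on a uniform
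pair $(x,y)$ subject to $x_iy_i=w_i$ for all $i$. This function is called the
XOR-fiber of $P$~\cite{GSTW23}. Let $T_\rho$ be the usual noise operator.

\begin{corollary}
  For $0<\rho\le\rho^*(n,r)$, the function $T_\rho h$ is the expected output of
  a randomized decision tree that makes at most
  $5000\rho\,(\icost^\mu(P)+1)$ expected queries on a uniformly random input.
\end{corollary}
\begin{proof}
  The expected output of $P$ under $\sigma_{\rho z}$ is $T_\rho h(z)$. The
  average of $\sigma_{\rho z}$ over $z$ is $\mu$, so concavity gives
  $\E_z\icost^{\sigma_{\rho z}}(P)\le\icost^\mu(P)$.
\end{proof}

\section{The Information Complexity of Correlated Sources and Gap-Hamming} \label{sec:apps}

We now turn to Theorems~\ref{thm:samp-inf} and~\ref{thm:ghd-inf}. Throughout
this section each player has $nm$ bits, indexed by pairs
$(i,\ell)\in[n]\times[m]$. We let $\sigma_\theta^m$ denote the distribution under
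which coordinate $(i,\ell)$ has correlation $\theta_i$.

\subsection{Correlated Sources}

\paragraph{The Data Processing Approach.~}
Hadar et al.~\cite{HLPS19} show that, for a single correlation $\theta$, the
transcript of a $C$-bit protocol has divergence $O(\theta^2C)$ from its
distribution on independent inputs. This is what $O(C)$ coin tosses would give,
and it is sharp. However, a bound on divergence does not identify the
coordinates on which the protocol spends its effort, nor how this choice depends
on what it has already learned. A simulation does both.

\paragraph{Our Approach.~}
We view a small correlation as a correlation of size $\rho$ whose sign is
slightly biased. The tree of Theorem~\ref{thm:sim} reads about $\rho I$ of these
signs, and the next lemma manufactures each of them from about $1/\rho^2$ raw
samples. Its first step, a random walk, is the standard way to amplify a bias,
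and is used for this purpose in~\cite{BB20}.

\begin{lemma} \label{lem:amp}
  Let $0<\delta\le1/100$. There is a procedure that, given coins of an unknown
  mean $t$ with $|t|\le\delta/20$, outputs a coin of mean exactly $t/\delta$,
  using $O(1/\delta^2)$ coins in expectation.
\end{lemma}
\begin{proof}
  Put $d=\lceil1/\delta\rceil$. Add up coins until the sum reaches $\pm d$, and
  take the sign of the sum. By the gambler's ruin formulas, this uses at most
  $d^2$ coins in expectation, and yields a coin of mean
  $\beta=\tanh(d\artanh t)$. Note that $|\beta|\le1/8$.

  Next, we make a coin of mean $4\beta$. Put
  $p=(1+\beta)/2\in[\frac7{16},\frac9{16}]$. By Fact~\ref{fact:huber} we can
  simulate the probability $p'=\frac85(1-p)\le\frac9{10}$, and then the
  probability $\frac52(1-p')=(1+4\beta)/2\le\frac34$. This uses $O(1)$ coins of
  mean $\beta$ in expectation.

  Finally, we have $t/\delta=\psi(\beta)$, where
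  $\psi(\zeta)=\tanh(\artanh(\zeta)/d)/\delta$. On the complex disc
  $|\zeta|\le1/2$ we have $|\artanh\zeta|\le0.55$, and
  $|\tanh\xi|\le1.2|\xi|$ whenever $|\xi|\le0.55$. Hence $\psi$ is analytic on
  this disc, and bounded there by $1$. By Cauchy's estimates,
  $\psi(\beta)=\sum_{j\ge1}c_j(4\beta)^j$ with real coefficients
  $|c_j|\le2^{-j}$. With probability $|c_j|$, we output $\sign(c_j)$ times the
  product of $j$ coins of mean $4\beta$. With the remaining probability, we
  output a fair coin.
\end{proof}

\begin{theorem}[Precise restatement of Theorem~\ref{thm:samp-inf}] \label{thm:samp}
  Let $P$ be an $r$-round protocol on $\b^{nm}\times\b^{nm}$, let
  $\theta^0\in[-\frac12,\frac12]^n$, and put $\rho=\rho^*(nm,r)$. Then there is
  an algorithm with the following property for every $\theta$ with
  $\|\theta-\theta^0\|_\infty\le\rho/40$. Given adaptive access to coins of means
  $\theta_1,\ldots,\theta_n$, it samples exactly the transcript of $P$ under
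  $\sigma^m_\theta$, and its expected number of tosses is
  \[
    O\Big(\big(\icost^{\sigma_\theta^m}(P)+1\big)\,\Lambda(nm,r)\Big) \, .
  \]
\end{theorem}
\begin{proof}
  Put $\Delta=\theta-\theta^0$. Let $P'$ be the following $r$-round protocol.
  Independently for each coordinate $(i,\ell)$, with probability $1/2$, the
  players overwrite their two bits by a publicly sampled pair of correlation
  $2\theta_i^0$. Then they run $P$. If the input of $P'$ is drawn from
  $\sigma^m_{2\Delta}$, then the input passed to $P$ has distribution
  $\sigma_\theta^m$. The transcript of $P$ depends on the original input and the
  new public coins only through the input passed to $P$. Hence, by data
  processing,
  \[
    \icost^{\sigma^m_{2\Delta}}(P') \le \icost^{\sigma^m_\theta}(P) \, .
  \]

  Let $Z\in\b^{nm}$ have independent entries with $\E Z_{i,\ell}=2\Delta_i/\rho$.
  Since $\sigma_{\rho z}$ is multilinear in $z$, we have
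  $\E_Z\sigma_{\rho Z}=\sigma^m_{2\Delta}$. Apply Theorem~\ref{thm:sim} to $P'$,
  and run the resulting tree on $Z$. Its output contains a correctly distributed
  transcript of $P$. By concavity, its expected number of queries is at most
  $5000\rho(\icost^{\sigma^m_\theta}(P)+1)$.

  We generate $Z_{i,\ell}$ when it is first queried. A fair random choice between
  a coin of mean $\theta_i$ and a coin of the known mean $-\theta_i^0$ has mean
  $t=\Delta_i/2$. Lemma~\ref{lem:amp}, with $\delta=\rho/4$, turns
  $O(1/\rho^2)$ such coins into one of mean $2\Delta_i/\rho$. Each query uses
  fresh coins, so the two expectations multiply.
\end{proof}

\subsection{The Gap-Hamming Gadget}

\paragraph{Previous Approaches.~}
Comparing one random coordinate decides $\ghd_m$ with advantage
$\Omega(1/\sqrt m)$ on every input in its promise. Thus every subfunction of
$\ghd_m$ has discrepancy $\Omega(1/\sqrt m)$, and the lifting theorems
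of~\cite{GPW17,CFK21,MM22} do not apply unless $m=n^{\Omega(1)}$.

\paragraph{Our Approach.~}
A correlation slightly above $1/\sqrt m$ puts all $n$ instances inside the
promise with high probability. For polylogarithmic $m$, this correlation is
already small enough for our simulation.

\begin{theorem}[Precise restatement of Theorem~\ref{thm:ghd-inf}] \label{thm:ghd}
  Put $\eta=\big(1+\sqrt{2\ln(100n)}\big)/\sqrt m$, and suppose that
  $\eta\le\rho^*(nm,r)/40$. Then every partial Boolean function $f$ on $\b^n$
  satisfies
  \[
    \IC^{[r]}(f\circ\ghd_m)+1
    = \Omega\bigg(\frac{\Rdt(f)}{\eta}
      + \frac{\noisyR(f)}{\eta^2\,\Lambda(nm,r)}\bigg) \, .
  \]
\end{theorem}
\begin{proof}
  Let $P$ be an $r$-round protocol for $f\circ\ghd_m$, with error $1/4$ and with
  information cost at most $I$ under every distribution. Fix $w$ in the domain of
  $f$, and draw the input from $\sigma^m_{\eta w}$. By Hoeffding's inequality,
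  the $i$th instance of $\ghd_m$ fails to have the value $w_i$ with probability
  at most $\exp(-(\eta\sqrt m-1)^2/2)=1/(100n)$. So $P$ outputs $f(w)$ with
  probability at least $0.74$.

  Apply Theorem~\ref{thm:sim} with $\rho=\eta$, and answer a query to
  $z_{i,\ell}$ by reading $w_i$. This computes $f$ with error $0.26$, using
  $O(\eta(I+1))$ expected queries. Aborting at $20$ times this bound raises the
  error to at most $0.31$. Hence $\Rdt(f)=O(\eta(I+1))$.

  Next, apply Theorem~\ref{thm:samp} with $\theta^0=0$ and $\theta=\eta w$. Each
  toss is a noisy query of cost $\eta^2$. Hence
  $\noisyR(f)=O(\eta^2(I+1)\Lambda(nm,r))$.
\end{proof}

Theorem~\ref{thm:ghd-inf} follows on taking $r=nm+1\ge\RR(f\circ\ghd_m)$. Then
$\Lambda(nm,r)=O(\log(2nm))$, and the hypothesis on $\eta$ holds once $m$ exceeds
a large constant times $\log^3(2n)$.

\section{Proof of the Elimination Lemma} \label{sec:elim}

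It remains to prove Lemma~\ref{lem:elim}, which is the technical core of this
work. We write $\Lambda=\Lambda(n,r)$. Note that $\Lambda\ge1$ and
$\rho\le10^{-5}$.

\subsection{Preparatory Work and Proof Overview}

Write the inputs of $H$ as $x=(u,a)$ and $y=(v,b)$, where $a,b\in\b$ are the bits
in coordinate $k$. For a partial or complete transcript $\pi$, let
$\alpha_\pi(u,a)$ be the product of the probabilities of Alice's messages in
$\pi$. Define $\beta_\pi(v,b)$ likewise for Bob. The probability of reaching
$\pi$ is then
\[
  c_z(\pi)\,\alpha_\pi(u,a)\,\beta_\pi(v,b) \, ,
\]
where $c_z(\pi)$ is the probability of the public coin if the oracle answers in
$\pi$ agree with $z$, and is $0$ otherwise. We can write
\[
  \alpha_\pi(u,a)=\bar\alpha_\pi(u)\big(1+aA_\pi(u)\big) \, , \qquad
  \beta_\pi(v,b)=\bar\beta_\pi(v)\big(1+bB_\pi(v)\big) \, ,
\]
with $A_\pi,B_\pi\in[-1,1]$. We take $A_\pi=0$ if $\bar\alpha_\pi=0$, and
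similarly for $B_\pi$.

In the {\em null process}, the players receive only $u$ and $v$. At $\pi$, Alice
sends the message $e$ with probability $\bar\alpha_{\pi e}(u)/\bar\alpha_\pi(u)$,
and Bob acts similarly. This is how $H$ behaves when $a$ and $b$ are independent.
Let $p_0(\pi\mid u,v)=c_z(\pi)\bar\alpha_\pi(u)\bar\beta_\pi(v)$ be the resulting
distribution of the complete transcript. Let $p(\pi\mid u,v)$ be its distribution
in $H$, where $(a,b)$ has correlation $\rho z_k$. Averaging over $(a,b)$ gives
\begin{equation} \label{eq:density}
  p(\pi\mid u,v) = p_0(\pi\mid u,v)\cdot D \, , \qquad
  D := 1+\rho z_k A_\pi(u)B_\pi(v) \, .
\end{equation}
We write $A$ and $B$ for the values at the complete transcript. We write $\E$ and
$\E_0$ for expectations in $H$ and in the null process, respectively. In both
cases $(U,V)\sim\sigma_{(\rho z_1,\ldots,\rho z_{k-1})}$. The number in the
lemma will be
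\[
  \cE := \E_0[A^2+B^2] \, .
\]

\paragraph{The Setup.~}
In the null process, $A_\pi$ is a martingale that starts at $0$ and moves only
during Alice's turns. It will be convenient to make it move continuously. On her
turn at $\pi$, Alice uses Fact~\ref{fact:skor} to draw, privately, a continuous
martingale path that starts at $A_\pi$ and whose endpoint is distributed as
$A_{\pi e}$. She then draws her message $e$ conditioned on $A_{\pi e}$ being this
endpoint. Her messages have the same distribution as before, and her paths join
up into one continuous martingale that runs from $0$ to $A$. Bob does the same.

For $j\ge0$, let $A^{(j)}$ be Alice's path stopped when its absolute value first
reaches $2^{-j}$, and define $B^{(j)}$ likewise. We use the same symbols for the
final values of these processes. Each of them is a martingale bounded by
$2^{-j}$. Also $A^{(0)}=A$ and $B^{(0)}=B$, because a martingale in $[-1,1]$
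cannot leave $\pm1$. Given $(u,v,\pi)$, the two players' paths are independent.

The null process does not need $z_k$, and by~\eqref{eq:density} it is wrong only
by the term $\rho z_kAB$. To restore this term, we use the telescoping sum
\begin{equation} \label{eq:tele}
  AB = \sum_{j\ge0}\Big[\big(A^{(j)}-A^{(j+1)}\big)B^{(j)}
     + A^{(j+1)}\big(B^{(j)}-B^{(j+1)}\big)\Big] \, .
\end{equation}
The two products at scale $j$ have size $O(4^{-j})$. So the players may ignore
such a product most of the time, and reproduce it in magnified form with
probability about $\rho4^{-j}$. Even then, the product is zero until one
particular player's path reaches $2^{-j-1}$ in absolute value, and that player can
postpone the query until this happens. The total probability of a query is
therefore $O(\rho\cE)$.

The danger is that the decision to query depends on $u$ or $v$, and so reveals
information about coordinates that have yet to be eliminated. We shall show that
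this leak is $O(\rho\Lambda\cE)$, up to a small additive term. On the other hand,
removing coordinate $k$ saves $\Omega(\cE)$ information. Our hypothesis on $\rho$
says precisely that the saving wins.

Charging each coordinate through the chain rule is the basic idea
of~\cite{CSWY01,BJKS04}, and cutting a martingale at dyadic levels is a classical
device in martingale theory; see, e.g.,~\cite{BG70}. Here we use the pieces of the
martingale as strategies for the players.

\subsection{The Actual Proof}

\subsubsection*{Constructing the New Hybrid}

Along with the public coin of $H$, the players of $H'$ publicly draw a uniform
sign $s\in\b$ and a {\em mode} $\omega$. Each mode has a probability $w_\omega$,
and comes with two martingales. The first, $F_\omega$, belongs to one of the
players, whom we call the {\em leader}. The second, $G_\omega$, belongs to the
other player. For each $j\ge0$ there are two modes:
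\[
  \begin{array}{cccc}
    \text{leader} & w_\omega & F_\omega & G_\omega \\[2pt] \hline \\[-9pt]
    \text{Alice} & 6\rho\,4^{-j} & \frac{2^j}{3}\big(A^{(j)}-A^{(j+1)}\big)
      & 2^{j-1}B^{(j)} \\[4pt]
    \text{Bob} & 6\rho\,4^{-j} & \frac{2^j}{3}\big(B^{(j)}-B^{(j+1)}\big)
      & 2^{j-1}A^{(j+1)}
  \end{array}
\]
These {\em active} modes have total probability $16\rho$. The remaining
probability goes to an {\em idle} mode, in which $F_\omega=G_\omega=0$ and the
players simply run the null process. All of these martingales start at $0$ and are
bounded by $1/2$ in absolute value. By~\eqref{eq:tele},
\begin{equation} \label{eq:modes}
  \sum_\omega w_\omega F_\omega G_\omega = \rho AB \, .
\end{equation}

Let $M$ be a positive martingale that starts at $1$ and is determined by one
player's path. To {\em tilt by $M$}, that player draws the path and message of each
of her turns with density $M_{\mathrm{after}}/M_{\mathrm{before}}$ relative to the
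null process. This is a probability density by the martingale property. The ratios
telescope, so the probability of an entire execution is multiplied by the final
value of $M$.

In an active mode, the leader tilts by $1+sz_kF_\omega$, and the other player tilts
by $1+sG_\omega$. We must explain how the leader does this, since she does not know
$z_k$ at the start. At scale $j$, the process $F_\omega$ is zero until her path
first reaches $2^{-j-1}$ in absolute value. Until that moment, tilting has no
effect, and she follows the null process. If that moment comes, she pauses her path
and sends a special message ``ask'', upon which $z_k$ is queried. She then takes an
extra turn, in which she completes the path and the message according to the tilted
distribution. By optional stopping at the moment of the pause, this two-step
procedure draws the whole turn with the required density.

The queries of $H$ are made just as before. Thus $H'$ is a $(k-1)$-hybrid with at
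most $T+1$ turns, and its definition does not depend on $z$. Its transcript is
equivalent to a pair $(\pi,N)$, where $\pi$ is a transcript of $H$ and
$N=(\omega,s,\tau)$. Here $\tau\in[T]$ is the turn of $\pi$ during which the leader
asks, and $\tau=\infty$ if nobody asks. The map in the lemma is
$(\pi,N)\mapsto\pi$.

For fixed $(u,v,\pi)$, let $\langle\cdot\rangle$ denote the conditional expectation
over the players' paths in the null process. In an active mode, $\tau$ is a function
of the leader's path. Put
\[
  g_\omega=\langle G_\omega\rangle \, , \qquad
  h_{\omega,t}=\langle\mathbf 1_{\tau=t}\rangle \, , \qquad
  h_\omega=\sum_{t\in[T]}h_{\omega,t} \, .
\]
By construction, the probability that $H'$ produces $(\pi,\omega,s,t)$ on input
$(u,v)$ is
\begin{equation} \label{eq:joint}
  p_0(\pi\mid u,v)\cdot\frac{w_\omega}{2}\cdot
  \big\langle(1+sz_kF_\omega)\mathbf 1_{\tau=t}\big\rangle\cdot(1+sg_\omega) \, .
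\end{equation}

\begin{claim} \label{clm:exact}
  The triple $(U,V,\pi)$ has the same distribution in $H'$ as in $H$.
\end{claim}
\begin{proof}
  Sum~\eqref{eq:joint} over $t$ and $s$. The terms linear in $s$ cancel, and the two
  paths are conditionally independent. So we obtain
  $p_0(\pi\mid u,v)\,w_\omega\,(1+z_k\langle F_\omega G_\omega\rangle)$. Now sum over
  $\omega$. By~\eqref{eq:modes}, the result is $p_0(\pi\mid u,v)\,D$, which equals
  $p(\pi\mid u,v)$ by~\eqref{eq:density}.
\end{proof}

\subsubsection*{Upper Bounding the Query Probability}

\begin{claim} \label{clm:ask}
  We have $\E_0\sum_\omega w_\omega h_\omega\le128\rho\,\cE$.
\end{claim}
\begin{proof}
  Let $A^*$ be the largest absolute value on Alice's path. In her mode at scale $j$,
  we have $\tau<\infty$ exactly when $2^{-j}\le2A^*$. Her modes therefore contribute
  \[
    6\rho\,\E_0\sum_{j\ge0:\;2^{-j}\le2A^*}4^{-j}
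    ~\le~ 6\rho\cdot\frac{16}{3}\,\E_0\big[(A^*)^2\big]
    ~\le~ 128\rho\,\E_0[A^2] \, ,
  \]
  where the last step is Doob's $L^2$ maximal inequality. Bob's modes are bounded in
  the same way.
\end{proof}

Both tilts are at most $3/2$. So, by~\eqref{eq:joint}, the probability that $H'$
queries $z_k$ is at most $\frac94\cdot128\rho\cE=288\rho\cE$. By
Claim~\ref{clm:exact}, the expected number of its other queries is $\qcost_z(H)$.
This proves~\eqref{eq:elim-q}.

\subsubsection*{Lower Bounding the Information Saved}

By the chain rule and Claim~\ref{clm:exact}, we have
\begin{equation} \label{eq:chain}
  \icost_z(H')-\icost_z(H) = \I(UV:N\mid\pi)-\I(ab:\pi\mid UV) \, .
\end{equation}
The first term on the right refers to $H'$, and is the information leaked. The second
refers to $H$, and is the information saved.

\begin{claim} \label{clm:save}
  We have $\I(ab:\pi\mid UV)\ge\cE/8$.
\end{claim}
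\begin{proof}
  Given $(u,v,b)$, the bit $a$ has mean $\kappa=\rho z_kb$. Given also $\pi$, its
  distribution is proportional to $(1+\kappa a)(1+Aa)$, so its mean is
  $(\kappa+A)/(1+\kappa A)$. The two means differ by
  \[
    \frac{|A|(1-\rho^2)}{1+\kappa A} \ge (1-\rho)|A| \, .
  \]
  By Pinsker's inequality, and then by~\eqref{eq:density},
  \[
    \I(ab:\pi\mid UV) \ge \I(a:\pi\mid UVb)
    \ge \frac{(1-\rho)^2}{2}\,\E[A^2]
    \ge \frac{(1-\rho)^3}{2}\,\E_0[A^2] \ge \frac14\,\E_0[A^2] \, .
  \]
  The same holds with $B$ in place of $A$. Averaging the two bounds proves the claim.
\end{proof}

\subsubsection*{Upper Bounding the Information Leaked}

We first bound the effect of the second player's tilt.

\begin{claim} \label{clm:sign}
  We have $\E_0\sum_\omega4w_\omega g_\omega^2\le6\rho\Lambda\cE+16\rho/n$.
\end{claim}
\begin{proof}
  Since $g_\omega^2\le\langle G_\omega^2\rangle$, the left hand side is at most
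  \[
    6\rho\sum_{j\ge0}\E_0\Big[\big(B^{(j)}\big)^2+\big(A^{(j+1)}\big)^2\Big] \, .
  \]
  Stopping a bounded martingale does not increase its second moment. So the $j$th
  summand is at most $\min\{\cE,\,2\cdot4^{-j}\}$. Put
  $J=\lceil\log_4n\rceil\le\Lambda$. The summands with $j<J$ add up to at most
  $\Lambda\cE$, and the others add up to at most $\frac83\cdot4^{-J}\le\frac{8}{3n}$.
\end{proof}

\begin{claim} \label{clm:leak}
  We have $\I(UV:N\mid\pi)\le3086\,\rho\Lambda\cE+64\rho/n$.
\end{claim}
\begin{proof}
  Let $\nu$ be the distribution of $N$ given $(u,v,\pi)$. It is obtained by
  dividing~\eqref{eq:joint} by $p_0(\pi\mid u,v)\,D$. We shall compare $\nu$ with the
  following fixed weights, where $\gamma=1/(n(n+r))$:
  \begin{align*}
    q(\omega,s,\infty) &= w_\omega/2 && \text{for every mode $\omega$} \, ,\\
    q(\omega,s,t) &= \gamma w_\omega/2
      && \text{for every active mode $\omega$ and every $t\in[T]$} \, .
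  \end{align*}
  Let $|q|$ be their sum. As $q$ does not depend on the inputs, we have
  $\I(UV:N\mid\pi)\le\E\big[\dkl{\nu}{q/|q|}\big]$. Put
  $\phi(\xi)=\xi\ln\xi-\xi+1$. Using $\ln|q|\le|q|-1$, we get
  \[
    \dkl{\nu}{q/|q|} \le \sum_N q(N)\,\phi\big(\nu(N)/q(N)\big) \, .
  \]

  First consider the outcomes with $\tau=\infty$. If the leader never asks, then
  $F_\omega=0$. Hence $\nu/q=(1-h_\omega)(1+sg_\omega)/D$. This includes the idle
  mode, for which $g_\omega=h_\omega=0$. Since $\phi(\xi)\le(\xi-1)^2$,
  \[
    \phi(\nu/q)
    \le \bigg(\frac{|g_\omega|+\frac32h_\omega+\rho|AB|}{1-\rho}\bigg)^2
    \le 4g_\omega^2+9h_\omega+\rho\,(A^2+B^2) \, .
  \]

  Next consider the outcomes with $\tau=t\in[T]$. Both tilts are at most $3/2$, and
  $D\ge1-\rho$. Hence $\nu\le3h_{\omega,t}\,w_\omega/2$, and in particular
  $\ln(\nu/q)\le\ln(3/\gamma)=\Lambda$. It follows that
  $q\,\phi(\nu/q)\le\Lambda\nu+q$. Summed over all these outcomes, this is at most
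  \[
    3\Lambda\sum_\omega w_\omega h_\omega+16\rho\,T\gamma
    ~\le~ 3\Lambda\sum_\omega w_\omega h_\omega+\frac{16\rho}{n} \, .
  \]

  Adding the two contributions and using $\Lambda\ge1$, we obtain
  \[
    \dkl{\nu}{q/|q|} \le \sum_\omega4w_\omega g_\omega^2
      +12\Lambda\sum_\omega w_\omega h_\omega+\rho\,(A^2+B^2)+\frac{16\rho}{n} \, .
  \]
  By Claims~\ref{clm:ask} and~\ref{clm:sign}, the expectation of the right hand side
  in the null process is at most $(6+1536+1)\rho\Lambda\cE+32\rho/n$. The right hand
  side is nonnegative and $D\le2$, so its expectation in $H$ is at most twice as
  large.
\end{proof}

\subsubsection*{Completing the Proof}

Substituting Claims~\ref{clm:save} and~\ref{clm:leak} into~\eqref{eq:chain} gives
\[
  \icost_z(H')-\icost_z(H)
  \le \Big(3086\,\rho\Lambda-\frac18\Big)\cE+\frac{64\rho}{n} \, .
\]
Since $\rho\Lambda\le10^{-5}$, the coefficient of $\cE$ is at most $-1/16$. This
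proves~\eqref{eq:elim-i}, and with it the lemma. \qed

\medskip

This last step is the only one that needs $\rho$ to be smaller than a constant. A query
can reveal about $\Lambda$ nats, through the identity of its coordinate and the time at
which it is made. For constant $\rho$, we do not know how to stop this information from
causing more queries than were needed to reveal it. That is the obstacle to proving
Conjecture~\ref{conj:main} by our method.

\end{document}
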